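\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.6em,itemsep=3pt}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}\newcommand{\C}{\mathbf C}
\newcommand{\Qbar}{\overline{\mathbf Q}}\newcommand{\Gm}{\mathbf G_m}
\newcommand{\A}{\mathcal A}\newcommand{\G}{\mathcal G}\newcommand{\OO}{\mathcal O}
\newcommand{\ol}[1]{\overline{#1}}\newcommand{\eps}{\varepsilon}
\newcommand{\bL}{\ol L}\newcommand{\bT}{\ol T}\newcommand{\bQ}{\ol Q}
\newcommand{\bN}{\ol N}\newcommand{\bM}{\ol M}\newcommand{\bH}{\ol H}
\newcommand{\bD}{\ol D}\newcommand{\bE}{\ol E}\newcommand{\one}{\ol{\mathbf 1}}
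\newcommand{\hh}{\widehat h}\newcommand{\ddc}{dd^c}\newcommand{\an}{\mathrm{an}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title[Equidistribution in semiabelian schemes]
{Equidistribution, height bounds, and torsion counts in semiabelian schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that generic sequences of small points on a non-degenerate
subvariety of a semiabelian scheme over a number field are equidistributed
at every place. Both the abelian quotient and the extension class may vary.
The theorem contains K\"uhne's theorem for a fixed semiabelian variety and
the theorem of K\"uhne and Yuan--Zhang for abelian schemes. We characterize
non-degeneracy by the positivity of one intersection number, prove a height
inequality, and give a numerical criterion for the density of small points.
We deduce a Bogomolov theorem in the toric directions, with no condition on
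the abelian Betti rank, and an asymptotic formula for the number of torsion
values in the critical dimension. The proof combines a conservation law for
Monge--Amp\`ere masses on Betti leaves with a variational argument along a
degenerating family of nef bundles.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The equidistribution theorem of Szpiro, Ullmo and Zhang says that the Galois
orbits of a generic sequence of small points on a subvariety of an abelian
variety converge to a canonical measure \cite{SUZ}. It is the main input in
the proofs of the Bogomolov conjecture \cite{Ullmo,Zhang}. Bilu proved the
toric analogue, and Yuan a general theorem for semipositive adelic line
bundles \cite{Bilu,Yuan}. A general semiabelian variety is not covered by
these results, because its canonical height comes from an adelic bundle that
is not nef. Chambert-Loir treated the almost split case \cite{CL}, and
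K\"uhne the general case \cite{KuehneSA}; see also \cite{BS,Xue}.

For families of abelian varieties, the first equidistribution theorem is due
to DeMarco--Mavraki and concerns sections of elliptic surfaces \cite{DM}.
K\"uhne proved it at the archimedean places for every non-degenerate
subvariety of an abelian scheme, and Yuan--Zhang proved it at all places
\cite{KuehneFam,YZ}. Together with the height inequality of
Dimitrov--Gao--Habegger \cite{DGH}, it underlies the uniform forms of the
Bogomolov and Mordell--Lang theorems.

Semiabelian families have been studied more recently. Hultberg and
Han--Luo--Yu prove uniform height gaps for subvarieties of the fibres
\cite{Hultberg,HLY}. Nguyen-Dang proves the relative Manin--Mumford theorem,
shows that small points force full mixed Betti rank when the abelian rank is
maximal, and counts torsion values in a single analytic chart \cite{ND}. To
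our knowledge, the limit distribution of small points in such a family has
not been determined. That is the problem solved here.

\subsection{Equidistribution in semiabelian schemes}
Let $F\subset\C$ be a number field, and let $B/F$ be a smooth, geometrically
irreducible, quasi-projective variety of dimension $m\ge1$. Let
\[
 0\longrightarrow\Gm^r\longrightarrow\G\longrightarrow\A\longrightarrow0
\]
be a semiabelian scheme over $B$, with $\A$ of relative dimension $g$. We
take the torus to be split, as it is after a finite \'etale cover. Let
$\sigma$ be a section of $\G$, with projection $p\in\A(B)$. A subvariety of a
semiabelian scheme is treated by taking for $B$ its smooth locus and for
$\sigma$ the tautological section.

Fix a symmetric, rigidified, relatively ample bundle $\Theta$ on $\A$. The
extension is given by rigidified line bundles $P_1,\dots,P_r$ on $\A$,
algebraically trivial on the fibres. The section $\sigma$ amounts to
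trivializations $\sigma_i$ of the $p^*P_i$. At a place $w$ put
$u_{i,w}=-\log\|\sigma_i\|_w$, for the canonical metric. On $B(\C)$ we write
simply $u_i$. The canonical height of $\sigma(b)$, for $b\in B(\Qbar)$, is
\[
 \hh(b)=\hh_\Theta(p(b))+\sum_w n_w\sum_{i=1}^r|u_{i,w}(b)|,
\]
where $w$ runs over the places of $F(b)$ and $n_w$ is the normalized local
degree. It vanishes exactly when $\sigma(b)$ is torsion. Its two terms are
the heights of adelic line bundles $\bL$ and $\bT$ on $B$, whose geometric
parts we denote by $L$ and $T$. A sequence $(b_n)$ is \emph{small} if
$\hh(b_n)\to0$, and \emph{generic} if it has no infinite subsequence in a
proper closed subset.

Locally on $B(\C)$, choose a basis $\lambda_1,\dots,\lambda_{2g+r}$ of the
period lattice of $\G$ whose last $r$ members are the standard periods of the
torus. Write
\begin{equation}\label{eq:betti}
 \log\sigma=\sum_{j=1}^{2g}x_j\lambda_j+\sum_{i=1}^rc_i\lambda_{2g+i},
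 \qquad x\in\R^{2g},\quad c\in\C^r.
\end{equation}
The section is \emph{non-degenerate} if the mixed Betti map $(x,c)$ is an
immersion at some point. Throughout the paper we put
\[
 a=\tfrac12\max\operatorname{rank}_\R dx,\qquad k=m-a,\qquad \Delta=L^aT^k.
\]
For a place $v$ of $F$, let $\mu_{b,v}$ be the probability measure on
$B_v^{\an}$ defined by the Galois orbit of $b$. Our main result is the
following.

\begin{theorem}[Equidistribution]\label{thm:equi}
Suppose that $\sigma$ is non-degenerate. Then $\Delta>0$. If $(b_n)$ is a
generic small sequence, then at every place $v$ the measures $\mu_{b_n,v}$
converge weakly to the probability measure
\[
 \mu_v=\Delta^{-1}\,c_1(\bL)_v^a\,c_1(\bT)_v^k .
\]
Moreover, for every integrable adelic line bundle $\bE$ on $B$,
\begin{equation}\label{eq:limit}
 \lim_{n\to\infty}h_{\bE}(b_n)=\Delta^{-1}\,\bL^a\bT^k\bE .
\end{equation}
\end{theorem}

The tautological section over a subvariety of a fixed semiabelian variety is
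always non-degenerate, so the theorem includes that of \cite{KuehneSA}. For
$r=0$ it is the theorem of \cite{KuehneFam,YZ}. Some hypothesis on $\sigma$
is needed: after pullback to $B\times\mathbf A^1$, the second coordinate of a
small sequence is arbitrary. Lemma~\ref{lem:measure} describes the limit on
$B(\C)$ by explicit densities on real submanifolds of codimension $k$.

The next statement gives the accompanying positivity results.

\begin{theorem}[Positivity and heights]\label{thm:positive}
One has $\Delta\ge0$, and $\Delta>0$ if and only if $\sigma$ is
non-degenerate. In that case the following hold.
\begin{enumerate}
\item For every integrable $\bM$ there are $\eta>0$, $C\in\R$ and a proper
closed subset $Z\subsetneq B$ such that $\hh\ge\eta\,h_{\bM}-C$ on
$(B\setminus Z)(\Qbar)$.
\item A generic small sequence exists if and only if $\bL^a\bT^{k+1}=0$ and
$\bL^{a+1}\bH^k=0$ for every nef $\bH$. It is enough to test the last
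condition on the single bundle \eqref{eq:H}.
\end{enumerate}
\end{theorem}

Part (i) applies to any Weil height on a compactification of $B$, and extends
the height inequality of \cite{DGH}. Part (ii) replaces the familiar abelian
criterion $\bL^{m+1}=0$.

\subsection{Height gaps and torsion counts}
Comparing the limit measures of several quotients of $\G$ gives a Bogomolov
theorem.

\begin{theorem}[Toric height gap]\label{thm:gap}
Suppose that $\sigma$ is non-degenerate and admits a generic small sequence.
Then the functions $u_1,\dots,u_r$ on $B(\C)$ span a real vector space of
dimension exactly $k$.

Consequently, if $\sigma$ is non-degenerate, the $u_i$ are linearly
independent, and $m<a+r$, then $\hh$ has a positive lower bound outside a
proper closed subset of $B$.
\end{theorem}

The abelian quotient is arbitrary here, and $a$ may be smaller than $g$. For
$a=g$, compare \cite[Theorem~1.3]{ND}. The independence condition is often
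easy to check. It holds if $\G$ and $p$ extend to a smooth $B'\supset B$ on
which the divisors of the $\sigma_i$ are linearly independent, since every
nontrivial combination of the $u_i$ then has a logarithmic singularity. The
theorem concerns only the toric directions. We do not prove that small points
force $a=g$, which is the abelian relative Bogomolov problem of \cite{DGH22}.

Our last result counts torsion values on the whole base. Let $Z_n$ be the set
of isolated points of $\{b:n\sigma(b)=0\}$, and let $d_\Theta$ be the degree
$\Theta^g$ of a fibre of $\A$.

\begin{theorem}[Torsion count]\label{thm:count}
Suppose that $\sigma$ is non-degenerate and $m=g+r$. Put $s=2g+r$. Then
\[
 \#Z_n\sim\frac{L^gT^r}{2^r\,r!\,d_\Theta}\,n^{s}\qquad(n\to\infty),
\]
and the sets $Z_n$ are equidistributed with respect to $\mu_v$ at every place
$v$. If $s\ge2$, the points of exact order $n$ in $Z_n$ satisfy the same
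asymptotic formula, with $n^s$ replaced by $n^s\prod_{\ell\mid n}(1-\ell^{-s})$,
the product being over primes.
\end{theorem}

For elliptic surfaces such a formula is in \cite{CDMZ}. The count in one
relatively compact chart is \cite[Corollary~2.12]{ND}. The new point is that
no positive proportion of the torsion values escapes to the boundary.

As a check on the constant, let $E$ be an elliptic curve with $\Theta=(0)$.
Let $B\subset E\times E$ be the complement of the curves $y=0$, $z=0$ and
$y=z$. Take $p=y$, extension parameter $z$, and for $\sigma_1$ a rational
section of the Poincar\'e bundle with divisor $\{y=z\}-\{y=0\}-\{z=0\}$. Then
$L\cdot T=2$, so $\#Z_n\sim n^3$. Indeed, over each nonzero $y\in E[n]$ the
multiple $n\sigma$ is a rational function of $z$ of degree $n$.

\subsection{Ingredients and method of the proof}
The bundle $\bT$ need not be nef. There is, however, a nef bundle $\bQ$,
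measuring the height of the extension class, such that
\[
 \bN_\eps=\bL+\eps\bT+\eps^2\bQ
\]
is nef for all rational $\eps>0$ \cite[Lemma~4.2]{ND}. The degree of $N_\eps$
is $\binom ma\Delta\eps^k+O(\eps^{k+1})$. Three further steps are needed.

The first is the positivity of $\Delta$. This number is the mass of a measure
carried by sets on which $k$ of the $u_i$ vanish, and the definition of
non-degeneracy does not say that such a set is nonempty. We replace $|u_i|$
by $|u_i-t_i|$. This changes the metric and leaves the geometric class
unchanged, so the mass does not depend on $t$. It is positive when the level
set passes through a suitable point of immersion.

The second is the vanishing of every arithmetic intersection that contains
$\bL^{a+1}$, once a generic small sequence exists. It follows from the height
inequality, which also bounds $h_{\bQ}$ along the sequence.

The third is the variational argument. By the second step, the perturbation
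$\bN_\eps+\gamma\eps\bE$ can be controlled with $\gamma$ independent of
$\eps$. Its effect has order $\eps$, whereas the sequence has
$\bN_\eps$-height $O(\eps^2)$ in the limit. Balancing a perturbation against
a degenerating family of bundles is K\"uhne's idea \cite{KuehneSA}.
Balla\"y--Sombra turned it into a general criterion, which also covers
quasi-projective varieties \cite{BS}. We give a direct argument of the same
kind. Limits of the form \eqref{eq:limit} go back to \cite{CLT}.

The proof of Theorem~\ref{thm:gap} follows the principle of Ullmo and Zhang
that two descriptions of one limit measure must agree. It uses neither
monodromy nor functional transcendence. Theorem~\ref{thm:count} follows from
equidistribution, a count in one chart, and a B\'ezout bound.

\subsection{Organization}
Section~\ref{sec:measures} introduces the adelic bundles, computes their
measures and characterizes non-degeneracy. Section~\ref{sec:equi} completes
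the proofs of Theorems~\ref{thm:equi} and~\ref{thm:positive}.
Sections~\ref{sec:gap} and~\ref{sec:count} prove Theorems~\ref{thm:gap}
and~\ref{thm:count}.

\section{Canonical heights and Betti leaves}\label{sec:measures}

\subsection{Adelic intersection theory}
By a bundle with an overline we mean an adelic $\Q$-line bundle in the sense
of \cite{YZ}. The same letter without the overline denotes its geometric
part. Integrable bundles are differences of nef ones. Heights and arithmetic
intersection numbers are divided by $[F:\Q]$. Let $\one$ be the trivial
bundle with Green function $1$ at all archimedean places. It is nef, its
height is $1$, and it may be multiplied by real numbers. We use the following
facts.

\begin{enumerate}[label=\textup{(Y\arabic*)}]
\item Arithmetic and geometric intersection numbers of integrable bundles are
multilinear, and $\bM_1\cdots\bM_m\one=M_1\cdots M_m$. They are nonnegative
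if all factors are nef, or if one is effective and the others are nef. Nef
bundles have nonnegative heights \cite[\S4.1]{YZ}.
\item If $\bM,\bM'$ are nef and $\bM^{m+1}>(m+1)\bM^m\bM'$, then $\bM-\bM'$
is big \cite[Theorem~5.2.2]{YZ}. Some multiple has a nonzero small section,
so $h_{\bM}\ge h_{\bM'}$ outside a proper closed subset.
\item If $\bM$ is nef and $M^m>0$, the essential minimum of $h_{\bM}$ is at
most $\bM^{m+1}/M^m$ \cite[Theorem~5.3.3]{YZ}.
\item For integrable $\bM_1,\dots,\bM_m$, the signed measure
$\nu=\prod_jc_1(\bM_j)_v$ on $B_v^{\an}$ is finite, of total mass
$M_1\cdots M_m$. Let $f$ be a model function on a projective compactification
of $B$, or a smooth function if $v$ is archimedean. Then $\ol\OO(f)$ is
integrable, its height at $b$ is $n_v\int f\,d\mu_{b,v}$, and
$\bM_1\cdots\bM_m\ol\OO(f)=n_v\int f\,d\nu$. Such functions are uniformly
dense among the continuous ones
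\cite[Lemma~5.4.4 and the proof of Theorem~5.4.3]{YZ}.
\end{enumerate}

There are only countably many closed subsets of $B_{\Qbar}$. Hence, from any
sequence of Zariski-dense subsets of $B(\Qbar)$, one can choose a generic
sequence with one term in each. We use this without further comment.

\subsection{The canonical bundles}
The bundles $\Theta$ and $P_i$ have canonical adelic extensions. They are
compatible with the theorem of the cube, and $\ol\Theta$ is nef
\cite[Theorems~6.1.1--6.1.3]{YZ}. Put $\bL=p^*\ol\Theta$. Let $\bD_i$ be the
adelic divisor of the section $\sigma_i$ of $p^*\ol P_i$. Its restriction to
$B$ is zero, and its Green functions are the $u_{i,w}$. For $t\in\R$ put
\[
 \bT_i(t)=\max(\bD_i-t\one,\ t\one-\bD_i),\qquad
 \bT_i=\bT_i(0),\qquad \bT=\sum_{i=1}^r\bT_i .
\]
The maximum is taken pointwise on Green functions and on the coefficients at
all divisorial valuations. Thus $h_{\bT}\ge0$ and $\hh=h_{\bL}+h_{\bT}$.
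Replacing $\sigma$ by $n\sigma$ replaces $\bL$ by $n^2\bL$ and $\bD_i$ by
$n\bD_i$ \cite[\S4.2]{ND}.

We need the following result \cite[Lemma~4.1]{ND}: if finitely many nef adelic
bundles have identified restrictions to $B$, then their maximum is a nef
adelic bundle. The next lemma is \cite[Lemma~4.2]{ND} with the shift $t$
added.

\begin{lemma}\label{lem:nef}
Each $\bT_i(t)$ is integrable and has geometric part $T_i$. There is a nef
bundle $\bQ$ such that $\bN_\eps=\bL+\eps\bT+\eps^2\bQ$ is nef for every
rational $\eps>0$.
\end{lemma}
\begin{proof}
We may assume $r\ge1$. The polarization is an isogeny. Hence, for some integer
$e>0$, the class of $eP_i$ in $\A^\vee(B)$ is the image of a section
$y_i\in\A(B)$. Put $\bQ_i=e^{-2}y_i^*\ol\Theta$. For $\eps=j/n$, the two
bundles $\bL\pm\eps\bD_i+\eps^2\bQ_i$ are, in some order, the two bundles
$(ne)^{-2}(nep\pm jy_i)^*\ol\Theta$. They are therefore nef. They remain nef
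after adding $\eps(|t|\mp t)\one$, and their maximum is then
\[
 \bL+\eps\bT_i(t)+\eps^2\bQ_i+\eps|t|\one .
\]
This bundle is nef, so $\bT_i(t)$ is integrable. Its geometric part does not
involve $t$, because that of $\one$ is trivial. Finally take $t=0$, replace
$\eps$ by $r\eps$, and average over $i$. This gives the last assertion with
$\bQ=r\sum_i\bQ_i$.
\end{proof}

\subsection{Measures on the level sets of the norms}
We work on $B(\C)$, and normalize $d^c$ by $\ddc\log|z|=\delta_0$. The
coordinates in \eqref{eq:betti} are real-analytic. The form $\omega=c_1(\bL)$
is the Betti form of $p$. It is semipositive, it has constant coefficients in
the $dx_j$, and its kernel is $\ker dx$; see \cite[\S2]{DGH}.

On a fibre of $\G$, the negative logarithms of the canonical norms form the
unique continuous homomorphism to $\R^r$ that extends $-\log|\cdot|$ on the
torus. It vanishes on the maximal compact subgroup, which is the image of the
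real span of the periods. Therefore
\[
 u_i=2\pi\Im c_i .
\]

Let $U$ be the dense open subset of $B(\C)$ on which $\omega$ has rank $a$. On
$U$ the level sets of $x$ form a foliation. Its leaves are complex manifolds
of dimension $k$, and $\omega^a$ is a transverse volume form. The periods and
$\log\sigma$ are holomorphic, so by \eqref{eq:betti} each $c_i$ is holomorphic
on the leaves. On a leaf, $u_i$ is thus pluriharmonic and $d^cu_i=-d\Re c_i$.

Let $I\subseteq\{1,\dots,r\}$ have $k$ elements. Call a point of $U$
\emph{$I$-regular} if $(c_i)_{i\in I}$ is a local coordinate system on the
leaf at that point. For $t\in\R^I$, let $V_{I,t}$ be the set of $I$-regular
points at which $u_i=t_i$ for all $i\in I$. It is a real submanifold of
dimension $2a+k$, possibly empty.

These submanifolds carry all the mass. The smoothing in the proof below is
also used, for $a=g$, in \cite[Lemma~4.5]{ND}.

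\begin{lemma}\label{lem:measure}
\leavevmode
\begin{enumerate}
\item A geometric intersection number of integrable bundles vanishes if more
than $a$ of its factors equal $L$.
\item The measure $\omega^a\wedge\bigwedge_{j=1}^k\ddc|u_{i_j}-t_j|$ is zero
if two indices $i_j$ agree. If the indices form a set $I$ of $k$ elements,
denote this measure by $\mu_{I,t}$. It is carried by $V_{I,t}$, and is given
there by the nowhere vanishing density
\begin{equation}\label{eq:density}
 2^k\,\Bigl|\omega^a\wedge\bigwedge_{i\in I}d^cu_i\Bigr| .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from (Y4), since $\omega^{a+1}=0$.

For (ii), put $\varphi_{j,\delta}=((u_{i_j}-t_j)^2+\delta^2)^{1/2}$ and
$S_\delta=\bigwedge_j\ddc\varphi_{j,\delta}$ for $0\le\delta\le1$. The
function $y\mapsto(y^2+\delta^2)^{1/2}$ is convex with slope between $-1$ and
$1$. Hence the currents $\ddc\varphi_{j,\delta}$ are locally bounded below,
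uniformly in $\delta$. Also $\varphi_{j,\delta}\to\varphi_{j,0}$ uniformly. By
Bedford--Taylor theory \cite{BT}, $S_\delta$ converges to $S_0$, and $S_0$ has
measure coefficients. The smooth form $\omega^a$ vanishes at every point
outside $U$, so $\omega^a\wedge S_0$ is carried by $U$.

Take a foliation box in $U$ with connected plaques $P_y$, and let $\nu$ be the
transverse measure defined by $\omega^a$. For a continuous function $\psi$
with compact support in the box and $\delta>0$, Fubini's theorem gives
\[
 \int\psi\,\omega^a\wedge S_\delta
 =\int\Bigl(\int_{P_y}\psi\bigwedge_j\ddc(\varphi_{j,\delta}|_{P_y})\Bigr)d\nu(y).
\]
The restrictions to $P_y$ are plurisubharmonic. The inner integrals converge
as $\delta\to0$. They are bounded uniformly in $y$ and $\delta$ by the
Chern--Levine--Nirenberg inequality. The formula therefore holds for
$\delta=0$ as well.

It remains to compute the measure on a plaque. For $\delta>0$ it is the
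pullback of a top-degree form under the holomorphic map
$(c_{i_1},\dots,c_{i_k}):P_y\to\C^k$. If the Jacobian of this map vanishes
identically, the limit is zero. This is the case when two indices agree.
Otherwise the zero set of the Jacobian is pluripolar, and it has no mass
because the potentials are locally bounded \cite{BT}. Outside that set the
$c_i$ are coordinates. In one variable, $\ddc|2\pi\Im c-t|$ is the measure
$2|d\Re c|$ on the line $2\pi\Im c=t$. Taking the product gives
\eqref{eq:density}.
\end{proof}

The total mass does not change when the level $t$ is moved. This proves the
first assertion of Theorem~\ref{thm:positive}.

\begin{proposition}\label{prop:mass}
For $|I|=k$ put $\Delta_I=L^a\prod_{i\in I}T_i$. Then $\Delta_I\ge0$ and
$\Delta=k!\sum_I\Delta_I$. The following are equivalent: $\Delta_I>0$; there
is an $I$-regular point; $V_{I,t}$ is nonempty for every $t\in\R^I$. In
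particular, $\Delta>0$ if and only if $\sigma$ is non-degenerate.
\end{proposition}
\begin{proof}
The curvature of $\bT_i(t_i)$ on $B(\C)$ is $\ddc|u_i-t_i|$. By
Lemma~\ref{lem:nef} and (Y4), the total mass of $\mu_{I,t}$ equals $\Delta_I$
for every $t$. In the same way, the terms of $L^aT^k$ with a repeated index
vanish. By Lemma~\ref{lem:measure}, $\mu_{I,t}$ is a positive measure, and it
is nonzero exactly when $V_{I,t}$ is nonempty. An $I$-regular point belongs
to some $V_{I,t}$. This proves the equivalences.

The immersion locus of $(x,c)$ is open, so it meets $U$ if it is nonempty. At
a point of $U$, the map is an immersion exactly when the $dc_i$ span the
holomorphic cotangent space of the leaf. This means that the point is
$I$-regular for some $I$.
\end{proof}

\section{Height bounds and equidistribution}\label{sec:equi}
In this section $\sigma$ is non-degenerate. The parameters $\eps,\gamma,\delta$
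are rational numbers in $(0,1]$, and implied constants do not depend on them.
By Lemma~\ref{lem:measure}(i), for every integrable $\bH$ we have
\begin{equation}\label{eq:degree}
 N_\eps^m=\binom ma\Delta\,\eps^k+O(\eps^{k+1}),\qquad
 N_\eps^{m-1}H=O(\eps^{k-1}).
\end{equation}

\subsection{The height inequality}
The term $\eps^2\bQ$ can be absorbed by a gain of order $\eps$. For $a=g$, the
same device gives the bounded-height statement of \cite[Lemma~4.7]{ND}.

\begin{proof}[Proof of Theorem~\ref{thm:positive}(i)]
Nef bundles have nonnegative heights, so we may assume that $\bM$ is nef. Put
$\bH=\bM+\bQ$. Since $\Delta>0$, \eqref{eq:degree} provides a $\gamma$ such
that
\[
 N_\eps^m>m\gamma\eps\,N_\eps^{m-1}H
\]
for all sufficiently small $\eps$. Fix one such $\eps$ with $\eps\le\gamma$.
The expression
\[
 (\bN_\eps+C\one)^{m+1}-(m+1)\gamma\eps\,(\bN_\eps+C\one)^m\bH
\]
is an affine function of $C$. Its slope is
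$(m+1)(N_\eps^m-m\gamma\eps N_\eps^{m-1}H)>0$, so it is positive for large
$C$. By (Y2), outside a proper closed subset,
\[
 h_{\bL}+\eps h_{\bT}+\eps^2h_{\bQ}+C\ge\gamma\eps\,(h_{\bM}+h_{\bQ}).
\]
Now $\eps^2h_{\bQ}\le\gamma\eps h_{\bQ}$ and $\eps h_{\bT}\le h_{\bT}$. Hence
$\hh+C\ge\gamma\eps\,h_{\bM}$.
\end{proof}

In particular, the height of every nef bundle is bounded along a generic small
sequence. This gives an arithmetic counterpart of Lemma~\ref{lem:measure}(i).

\begin{lemma}\label{lem:vanish}
Suppose that there is a generic small sequence. Then
$\bL^{a+1}\bM_1\cdots\bM_k=0$ for all integrable $\bM_1,\dots,\bM_k$.
\end{lemma}
\begin{proof}
By multilinearity we may take the $\bM_j$ nef. Let $\bH$ be their sum, and put
$J=\bL^{a+1}\bH^k$. By (Y1), it suffices to show that $J=0$.

Suppose that $J>0$. By (Y1) and Lemma~\ref{lem:measure}(i), there is $C>0$
such that
\[
 (\bL+\delta\bH)^{m+1}\ge J\delta^k,\qquad (L+\delta H)^m\le C\delta^k
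\]
for every $\delta$. Put $\eta=J/(2(m+1)C)$, and apply (Y2) to $\bL+\delta\bH$
and $\eta\one$. We obtain $h_{\bL}+\delta h_{\bH}\ge\eta$ outside a proper
closed subset depending on $\delta$. Along a generic small sequence $(b_n)$
this gives $\delta\sup_nh_{\bH}(b_n)\ge\eta$. The supremum is finite, and
$\eta$ does not depend on $\delta$. This is impossible for small $\delta$.
\end{proof}

\subsection{The variational argument}
We can now perturb $\bN_\eps$ by a fixed multiple of $\eps\bE$.

\begin{proof}[Proof of Theorem~\ref{thm:equi}]
We first show that, for integrable $\bE$,
\begin{equation}\label{eq:claim}
 e:=\bL^a\bT^k\bE>0\quad\Longrightarrow\quad\liminf_nh_{\bE}(b_n)\ge0 .
\end{equation}
Expand a power of $\bN_\eps$. By Lemma~\ref{lem:vanish}, the terms with more
than $a$ factors $\bL$ contribute nothing. For fixed integrable bundles and
$1\le j\le m+1$, it follows that
\begin{equation}\label{eq:orders}
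 \bN_\eps^{m+1-j}\bM_1\cdots\bM_j=O(\eps^{k+1-j}),\qquad
 \bN_\eps^m\bE=\binom ma e\,\eps^k+O(\eps^{k+1}).
\end{equation}
Write $\bE=\bE_1-\bE_2$ with $\bE_1,\bE_2$ nef. Put
$\bM=\bN_\eps+\gamma\eps\bE_1$ and $\bM'=\gamma\eps\bE_2$. In
$\bM^{m+1}-(m+1)\bM^m\bM'$, a term with $j\ge2$ factors $\gamma\eps\bE_i$ is
$O(\gamma^j\eps^{k+1})$ by \eqref{eq:orders}. Since $\bN_\eps^{m+1}\ge0$, we
get
\begin{align*}
 \bM^{m+1}-(m+1)\bM^m\bM'
 &=\bN_\eps^{m+1}+(m+1)\gamma\eps\,\bN_\eps^m\bE+O(\gamma^2\eps^{k+1})\\
 &\ge\gamma\eps^{k+1}\Bigl((m+1)\binom ma e-C(\gamma+\eps)\Bigr),
\end{align*}
with $C$ independent of $\gamma$ and $\eps$. Fix $\gamma$ so small that the
right side is positive for all $\eps\le\gamma$. By (Y2), for each such $\eps$
and all large $n$,
\[
 h_{\bL}(b_n)+\eps h_{\bT}(b_n)+\eps^2h_{\bQ}(b_n)+\gamma\eps\,h_{\bE}(b_n)\ge0 .
\]
The first two terms tend to zero. Hence
\[
 \liminf_nh_{\bE}(b_n)\ge-\frac\eps\gamma\,\sup_nh_{\bQ}(b_n).
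\]
The supremum is finite by Theorem~\ref{thm:positive}(i). Letting $\eps\to0$
proves \eqref{eq:claim}.

For an arbitrary integrable $\bE$, apply \eqref{eq:claim} to $\bE-t\one$ with
$t<\bL^a\bT^k\bE/\Delta$. This gives $\liminf_n h_{\bE}(b_n)\ge t$. The same
argument for $-\bE$ completes the proof of \eqref{eq:limit}.

Finally take $\bE=\ol\OO(f)$ as in (Y4). We obtain
$\int f\,d\mu_{b_n,v}\to\int f\,d\mu_v$. By density this holds for all
continuous functions on the compactification. So $\mu_v$ is positive, and it
has mass one on $B_v^{\an}$ by (Y4).
\end{proof}

\subsection{A numerical criterion for small points}
The vanishing conditions obtained above are also sufficient.

\begin{proof}[Proof of Theorem~\ref{thm:positive}(ii)]
Necessity follows from Lemma~\ref{lem:vanish} and from \eqref{eq:limit} with
$\bE=\bT$. Conversely, suppose that $\bL^a\bT^{k+1}=0$ and that
$\bL^{a+1}\bH^k=0$ for
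\begin{equation}\label{eq:H}
 \bH=\bL+\bN_1+\bQ .
\end{equation}
By (Y1), the product of $\bL^{a+1}$ with any $k$ factors chosen from
$\bL,\bN_1,\bQ$ is zero. Since $\bT=\bN_1-\bL-\bQ$, every term of
$\bN_\eps^{m+1}$ with more than $a$ factors $\bL$ vanishes. Among the other
terms, only the multiple of $\bL^a\bT^{k+1}$ has order less than $k+2$ in
$\eps$. Thus $\bN_\eps^{m+1}=O(\eps^{k+2})$.

By \eqref{eq:degree} and (Y3), there is $C$ such that the points with
$h_{\bN_\eps}\le C\eps^2$ are Zariski dense for all small $\eps$. They satisfy
$\hh\le\eps^{-1}h_{\bN_\eps}\le C\eps$. Letting $\eps\to0$ gives a generic
small sequence.
\end{proof}

\section{Comparison of measures and toric height gaps}\label{sec:gap}
Each set of $k$ toric coordinates gives its own formula for the limit measure.
The ratios of the resulting densities are derivatives of the remaining norms,
and so these derivatives must be constant.

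\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $(b_n)$ be a generic small sequence, and let $\mu$ be the limit of its
Galois orbits in $B(\C)$. The average of $|u_j|$ over the orbit of $b_n$ is at
most $[F:\Q]\,\hh(b_n)$. Hence $\mu$ is supported on $\{u_1=\dots=u_r=0\}$.

We claim that
\begin{equation}\label{eq:proportional}
 \mu_{I,0}=\Delta_I\,\mu\qquad\text{whenever }|I|=k.
\end{equation}
If $\Delta_I=0$, both sides vanish. Otherwise, push $\G$ out along the
projection $\Gm^r\to\Gm^I$. The new section has the same abelian projection,
and it is non-degenerate by Proposition~\ref{prop:mass}. Its canonical height
is at most $\hh$. By Theorem~\ref{thm:equi} and Lemma~\ref{lem:measure}(ii),
the orbits of the $b_n$ converge to $\mu_{I,0}/\Delta_I$. This proves the
claim.

Choose $I$ with $\Delta_I>0$, and put $V=V_{I,0}$. It is nonempty by
Proposition~\ref{prop:mass}, and it lies in the support of $\mu$. Thus every
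$u_j$ vanishes on $V$. The forms $du_i$, $i\in I$, are a basis of the conormal
bundle of $V$. For $j\notin I$ there are therefore continuous real functions
$w_{ji}$ on $V$ such that
\[
 du_j=\sum_{i\in I}w_{ji}\,du_i,\qquad\text{and hence}\qquad
 d^cu_j=\sum_{i\in I}w_{ji}\,d^cu_i,
\]
at each point of $V$.

Put $I'=(I\setminus\{i\})\cup\{j\}$. A point of $V$ at which $w_{ji}\ne0$ is
$I'$-regular. Near such a point the manifolds $V$ and $V_{I',0}$ coincide,
since the first is contained in the second and their dimensions agree.
Formula \eqref{eq:density} gives $\mu_{I',0}=|w_{ji}|\,\mu_{I,0}$ there. By
\eqref{eq:proportional}, $|w_{ji}|=\Delta_{I'}/\Delta_I$. So the continuous
function $w_{ji}$ takes at most three values, and is locally constant.

Fix $b\in V$ and put $u=u_j-\sum_{i\in I}w_{ji}(b)u_i$. Near $b$, both $u$ and
$du$ vanish at the points of $V$. Choose a foliation box around $b$ in which
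$(c_i)_{i\in I}$ identifies every plaque $P$ with one polydisc centred on
$\R^k$. Then $P\cap V$ is the set of real points of this polydisc. The form
$\partial(u|_P)$ is holomorphic and vanishes at these points, so it is zero.
Thus $u$ is constant on $P$, and the constant is zero. It follows that $u$
vanishes near $b$. As $u$ is real-analytic and $B(\C)$ is connected, $u=0$
everywhere.

Every $u_j$ is therefore a real linear combination of the $u_i$ with $i\in I$.
These are linearly independent, because their differentials at $b$ are. This
proves the first assertion. If $\hh$ has no positive lower bound outside a
proper closed subset, there is a generic small sequence. Independence of all
the $u_i$ then gives $r=k=m-a$, which proves the second assertion.
\end{proof}

\section{Degree bounds and torsion counts}\label{sec:count}

\subsection{Isolated torsion values}
To apply Theorem~\ref{thm:equi} to the sets $Z_n$, we must show that a proper
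subvariety contains few of their points. The following bound needs no
non-degeneracy hypothesis.

\begin{lemma}\label{lem:bezout}
If $B$ is affine, then $\#Z_n=O(n^{m+a})$.
\end{lemma}
\begin{proof}
Let $\mathcal I$ be the ideal of the zero section of $\A$. Since $B$ is affine
and $\Theta$ is relatively ample, for some integer $l>0$ we can choose global
sections as follows. The sections $s_1,\dots,s_N$ generate
$\mathcal I\otimes\Theta^l$. The section $s_0$ of $\Theta^l$ and the sections
$t_i$ of $\Theta^l\otimes P_i$ restrict to $1$ on the zero section, with
respect to the rigidifications.

Let $(n\sigma)_i$ be the trivialization of $(np)^*P_i$ given by $n\sigma$. The
locus $\{n\sigma=0\}$ is the common zero set of the following sections of
$(np)^*\Theta^l$:
\begin{equation}\label{eq:equations}
 (np)^*s_\nu\quad(1\le\nu\le N),\qquad
 \frac{(np)^*t_i}{(n\sigma)_i}-(np)^*s_0\quad(1\le i\le r).
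\end{equation}
Together with $(np)^*s_0$, they generate this bundle and define a morphism
from $B$ to a projective space. Extend the morphism to a normal projective
compactification of $B$, and let $M_n$ be the pullback of $\OO(1)$. The
isolated zeros of \eqref{eq:equations} remain isolated in the zero set of $m$
general linear combinations of these sections. Since $M_n$ is globally
generated, the refined B\'ezout theorem \cite[\S\S12.2--12.3]{Fulton} gives
\[
 \#Z_n\le M_n^m .
\]

Choose a projective closure of $B$ whose boundary is the support of an
effective ample divisor $H$. As $\pi:\A\to B$ is projective, $\pi^*H$ is a
boundary divisor for $\A$. Hence there is an integer $j$ such that
$s_0,\dots,s_N$ are regular sections of the geometric adelic bundle
$l\Theta+j\pi^*H$, and $t_i$ is a regular section of $l\Theta+P_i+j\pi^*H$.
This integer does not depend on $n$.

Pull back by $np$, and use $T\ge0$ and $T\ge D_i$. All the sections that
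define $M_n$ are then regular sections of $ln^2L+nT+jH$. They generate $M_n$,
so $M_n\le ln^2L+nT+jH$. Therefore
\[
 M_n+l^{-1}Q\le ln^2N_{1/(ln)}+jH .
\]
Both sides are nef, and so are $M_n$ and $Q$. By (Y1),
\[
 M_n^m\le(ln^2L+nT+l^{-1}Q+jH)^m .
\]
By Lemma~\ref{lem:measure}(i), the right side is $O(n^{2a+(m-a)})$.
\end{proof}

\subsection{The global count}
Equidistribution determines the proportion of $Z_n$ that lies in a chart. A
lattice-point count in that chart then determines the total.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
We have $a\le g$, and non-degeneracy gives $k\le r$. Hence $a=g$ and $k=r$.
Put $I=\{1,\dots,r\}$. By Proposition~\ref{prop:mass}, $V_{I,0}$ is nonempty.
Near one of its points, $(x,c)$ is a real coordinate system on $B(\C)$. In
this chart $n\sigma=0$ means that $(x,c)\in n^{-1}\Z^s$, and all such points
are isolated.

Let $\mu$ be the measure of Theorem~\ref{thm:equi} on $B(\C)$, so that
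$\mu=r!\,\Delta^{-1}\mu_{I,0}$. We have $|\omega^g|=d_\Theta|dx|$. By
\eqref{eq:density}, $\mu_{I,0}$ is $2^rd_\Theta$ times Lebesgue measure in the
coordinates $(x,\Re c)$ on $\{\Im c=0\}$. Choose a continuous $\psi\ge0$ with
compact support in the chart and $\int\psi\,d\mu>0$. Convergence of Riemann
sums gives
\begin{equation}\label{eq:local}
 \frac1{n^s}\sum_{b\in Z_n}\psi(b)\longrightarrow
 \frac{\Delta}{2^r\,r!\,d_\Theta}\int\psi\,d\mu .
\end{equation}
In particular $\liminf_n\#Z_n/n^s>0$.

Let $Y\subsetneq B$ be closed. After a finite extension of $F$, partition $Y$
into finitely many smooth, affine, geometrically irreducible pieces. A point
of $Z_n$ on a piece is an isolated torsion value of the restricted section.
Each piece has dimension at most $g+r-1$ and abelian Betti rank at most $2g$.
Lemma~\ref{lem:bezout} therefore gives
\begin{equation}\label{eq:few}
 \#(Z_n\cap Y)=O(n^{s-1})=o(\#Z_n).
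\end{equation}

Now fix a place $v$, a compactly supported continuous function $f$ on
$B_v^{\an}$, and $\eta>0$. Consider the torsion values $b$ for which
$|\int f\,d\mu_{b,v}-\int f\,d\mu_v|>\eta$. They lie in a proper closed subset
$Y$. Otherwise they would contain a generic sequence of height zero, contrary
to Theorem~\ref{thm:equi}. The set $Z_n$ is a union of Galois orbits. By
\eqref{eq:few}, the average of $f$ over $Z_n$ is within $2\eta$ of
$\int f\,d\mu_v$ for large $n$. This proves that the $Z_n$ are
equidistributed. In particular
\[
 \frac1{\#Z_n}\sum_{b\in Z_n}\psi(b)\longrightarrow\int\psi\,d\mu,
\]
and comparison with \eqref{eq:local} gives the formula for $\#Z_n$.

Finally, $\G[n]$ is finite \'etale over $B$, so the order of $\sigma$ is
locally constant on $\{n\sigma=0\}$. Thus $Z_n$ is the disjoint union, over
$d\mid n$, of the sets of points of exact order $d$ in $Z_d$. Write
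$\#Z_n=(\kappa+\theta_n)n^s$, where $\kappa=\Delta/(2^rr!\,d_\Theta)$ and
$\theta_n\to0$. By M\"obius inversion, the number of points of exact order $n$
differs from $\kappa n^s\prod_{\ell\mid n}(1-\ell^{-s})$ by at most
$n^s\sum_{d\mid n}|\theta_{n/d}|\,d^{-s}$. For $s\ge2$ this is $o(n^s)$ by
dominated convergence, while the product is at least $\zeta(s)^{-1}$.
\end{proof}

\end{document}
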